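\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cre}{cre}
\DeclareMathOperator{\des}{des}

\title{Sampling regular graphs and Ramanujan graphs\\ of logarithmic girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

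\begin{document}

\begin{abstract}
For every $d\ge3$, there are efficient constructions of $d$-regular graphs on $n$ vertices with girth about $\log_{d-1}n$. These constructions are not known to produce a uniformly random such graph. Moreover, Ramanujan graphs of logarithmic girth have been known only when $d-1$ is a prime power.

We show that the switch dynamics samples an almost uniform $d$-regular graph of girth greater than $g$ in polynomial time whenever $320g(d-1)^g\le dn$. In the same range, the number of these graphs has a fully polynomial randomized approximation scheme. For fixed $d$, the range includes girth $(1-o(1))\log_{d-1}n$.

We then study the spectrum of the sampled graph for fixed $d$ and $g\le c\log_{d-1}n$. If $c<1$, its nontrivial eigenvalues have absolute value at most $2\sqrt{d-1}+n^{-\Omega(1)}$ with high probability. If $c<1/3$, it is Ramanujan with probability at least $0.66$ for large $n$. Hence Ramanujan graphs of logarithmic girth exist in every degree $d\ge3$, and can be found in expected polynomial time.

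As in the sampling local lemma for permutations of He, Qiu and Sun, a violated constraint can be repaired by a single transposition, and the repair interacts with few other moves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given integers $n$, $d\ge3$ and $g\ge2$ with $dn$ even, let $\cG(n,d,g)$ be the set of $d$-regular graphs on $[n]$ whose girth exceeds $g$. Producing members of this set is a classical task in combinatorics and coding theory. By the Moore bound, the set is empty unless $g\le2\log_{d-1}n+O(1)$. Three approaches have been studied extensively.
\begin{itemize}
\item \textbf{Combinatorial constructions.} Erd\H os and Sachs~\cite{ES63} obtained girth $\log_{d-1}n-O(1)$. Linial and Simkin~\cite{LS21} showed that a random greedy process reaches girth $c\log_{d-1}n$ for all fixed $d$ and $c<1$.
\item \textbf{Conditioning a random regular graph.} McKay, Wormald and Wysocka~\cite{MWW04} proved that if $(d-1)^{2g-1}=o(n)$, then a uniform $d$-regular graph has girth greater than $g$ with probability $\exp\bigl(-\sum_{\ell=3}^g(d-1)^\ell/(2\ell)+o(1)\bigr)$. Rejection sampling is therefore efficient only for $g=O(\log\log n)$.
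\item \textbf{Algebraic constructions.} Let $d=\lambda_1\ge\dots\ge\lambda_n$ be the adjacency eigenvalues of $G$, and put $\lambda(G)=\max\{\lambda_2,-\lambda_n\}$. The graph is \emph{Ramanujan} if $\lambda(G)\le2\sqrt{d-1}$. Lubotzky, Phillips and Sarnak~\cite{LPS88}, Margulis~\cite{Mar88} and Morgenstern~\cite{Mor94} constructed Ramanujan graphs of logarithmic girth when $d-1$ is a prime power.
\end{itemize}

Less is known about uniform generation. For $g=2$, the switch chain mixes rapidly on regular graphs~\cite{CDG07}, and a recent preprint extends this to all degree sequences~\cite{OAI26}. Without prescribed degrees, there are samplers for sparse graphs of constant girth~\cite{BMS18} and for triangle-free graphs~\cite{JPPS24}.

For the eigenvalues in general degree, Marcus, Spielman and Srivastava~\cite{MSS15} proved that bipartite Ramanujan graphs exist. Friedman~\cite{Fri08} showed that a random regular graph has $\lambda\le2\sqrt{d-1}+o(1)$ with high probability. Huang, McKenzie and Yau~\cite{HMY24} showed that it is Ramanujan with probability about $0.69$. None of these results gives logarithmic girth. Closest to our work, Paredes~\cite{Par21} removed the short cycles of a random regular graph and obtained girth $\Omega(\log_{d-1}n)$ together with $\lambda\le2\sqrt{d-1}+\varepsilon$, for any fixed $\varepsilon>0$.

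We treat both questions as problems about a random perfect matching with disjunctive constraints. The ground space $\cX$ is one of the following:
\begin{itemize}
\item the set of perfect matchings of $N$ points, all of which are called \emph{movable};
\item the set of perfect matchings between $N$ movable points and $N$ other points.
\end{itemize}
In both cases $S_N$ acts transitively on $\cX$ by relabelling the movable points. A \emph{constraint} is a nonempty partial matching $C$, and $M\in\cX$ \emph{violates} it if $C\subseteq M$. For a family $\cC$ of constraints, $\Omega(\cC)$ is the set of matchings that violate none of them. A transposition $s$ \emph{creates $C$ at $M$} if $C\subseteq sM$ and $C\not\subseteq M$. We use two parameters.
\begin{itemize}
\item The \emph{width} of $C$ is its number of pairs. The subfamilies of $\cC$ of width less than $\ell$ and at most $\ell$ are denoted by $\cC_{<\ell}$ and $\cC_{\le\ell}$.
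\item The \emph{activity} of $\cC$ is at most $D$ if the following holds for every $\ell\ge1$, every $M\in\Omega(\cC_{<\ell})$ and every point $x$: at most $D$ transpositions create at $M$ a member of $\cC_{\le\ell}$ that covers $x$.
\end{itemize}
For example, give each of $n$ vertices a cell of $d$ points, and let $\cC$ consist of the partial matchings that form cycles of length at most $g$. A uniform member of $\Omega(\cC)$ then represents a uniform member of $\cG(n,d,g)$.

\subsection{Sampling LLL}
Let $p$ be the violation probability of a constraint, and let $\Delta$ be the number of constraints related to it. The lopsided Lov\'asz Local Lemma (LLL)~\cite{ES91} guarantees a solution when $p\Delta$ is small, and Lu and Sz\'ekely~\cite{LS09} applied it to short cycles in regular graphs. General sampling theorems need more. In product spaces the condition is $p\Delta^2\lesssim1$~\cite{LWYZZ26}. For permutations, He, Qiu and Sun~\cite{HQS24} gave a sampler that requires $p\Delta^a$ to be small for a large constant $a$.

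These theorems do not apply to girth. A cycle of length $g$ has $p\approx N^{-g}$, and it shares a point with about $g(d-1)^gN^{g-1}$ other cycles. Thus $p\Delta$ is small when $g(d-1)^g\ll N$, whereas $p\Delta^2$ is unbounded already for triangles.

We follow~\cite{HQS24} in working with disjunctive constraints and imposing them one at a time. There, a violation is repaired by a transposition with a random partner. A discrepancy may reach any position, but most positions are \emph{inactive} and cannot pass it on through a constraint. Our activity parameter reflects a similar distinction among moves. We study two problems:
\begin{itemize}
\item \emph{Uniform generation at logarithmic girth.} Can one sample from $\cG(n,d,g)$, and approximate its size, in polynomial time for $g$ close to the Erd\H os--Sachs bound?
\item \emph{Ramanujan graphs of logarithmic girth.} Do they exist in every degree $d\ge3$?
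\end{itemize}
To our knowledge, both problems were open.

\subsection{Main results}
We answer both questions affirmatively. The algorithm is the \emph{switch dynamics} on $\Omega(\cC)$. With probability $1/2$ it stays at the current state $M$. Otherwise it picks a uniform transposition $s$, and moves to $sM$ if $sM\in\Omega(\cC)$.

\subsection*{Results on sampling}
Call $\cC$ \emph{testable} if, given $M$ and a point $x$, one can find in time $\mathrm{poly}(N)$ the least width of a violated constraint covering $x$, or report that there is none.

\begin{theorem}\label{thm:general}
Let $\cC$ have activity at most $D$, where $1\le D\le N/40$. Then $\Omega(\cC)$ is nonempty. From any initial state, the switch dynamics is within total variation distance $\varepsilon$ of the uniform distribution on $\Omega(\cC)$ after
\[
\bigl\lceil N^2\ln N+2N\ln(1/\varepsilon)\bigr\rceil
\]
steps. If $\cC$ is testable, then an initial state can be found in polynomial time, and $|\Omega(\cC)|$ has a fully polynomial randomized approximation scheme (FPRAS).
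\end{theorem}

\begin{theorem}\label{thm:girth}
Let $d\ge3$ and $g\ge2$. Let $d_1,\dots,d_n\in[d]$ have even sum $N$, and suppose that
\begin{equation}\label{eq:regime}
320\,g\,(d-1)^g\le N.
\end{equation}
The graphs on $[n]$ with these degrees and girth greater than $g$ can be sampled within total variation distance $\varepsilon$ of uniform in time $\mathrm{poly}(N,\log(1/\varepsilon))$. Their number has an FPRAS.
\end{theorem}

The polynomials do not depend on $d$ or $g$. Up to the constant, \eqref{eq:regime} is the existence condition $p\Delta\lesssim1$ of the local lemma. For regular graphs of fixed degree, it allows $g=\log_{d-1}n-\log_{d-1}\log n-O(1)$. It also covers triangle-free regular graphs of degree up to $\sqrt{n/960}$.

\subsection*{Results on eigenvalues}

\begin{theorem}\label{thm:spectrum}
Fix $d\ge3$ and $c\in(0,1)$. Let $2\le g\le c\log_{d-1}n$, and let $G$ be uniform in $\cG(n,d,g)$, where $n\to\infty$ with $dn$ even.
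\begin{enumerate}[(i)]
\item With probability $1-o(1)$,
\[
\lambda(G)\le2\sqrt{d-1}+n^{-\min\{2/3,\,1-c\}}\log^7n.
\]
\item If $c<1/3$, then $\lambda(G)<2\sqrt{d-1}$ with probability at least $0.66$ for all large $n$.
\end{enumerate}
\end{theorem}

When $g=\lfloor c\log_{d-1}n\rfloor$, the girth event has probability $\exp(-n^{\Omega(1)})$ in a random regular graph. The theorem therefore does not follow from~\cite{Fri08,HMY24} by conditioning.

\begin{corollary}\label{cor:ramanujan}
Fix $d\ge3$ and $c\in(0,1/3)$. For every large $n$ with $dn$ even, there is a $d$-regular Ramanujan graph on $n$ vertices with girth greater than $c\log_{d-1}n$. A Las Vegas algorithm finds one in expected polynomial time.
\end{corollary}

When $d-1$ is a prime power, the algebraic constructions have a larger girth constant, for special values of $n$. We do not know whether part (ii) of Theorem~\ref{thm:spectrum} extends to $c\ge1/3$.

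\subsection{Applications}
Theorem~\ref{thm:general} also gives samplers and approximation schemes for the following objects (Section~\ref{sec:applications}).

\textbf{Tanner graphs.} These are bipartite graphs with prescribed degrees and no short cycles, as used for low-density parity-check codes.

\textbf{Graph packings.} These are edge-disjoint placements of two graphs on one vertex set. Our condition is within a constant factor of the existence condition of Sauer and Spencer~\cite{SS78}.

\section{Technical overview}

\subsection{Techniques for sampling}

\subsubsection{Repair by inactive transpositions}
We impose the constraints in order of width. At each stage, almost every transposition that moves a given point $x$ removes all violations at $x$ and creates no new one. Two adjacent states can be repaired by the same transposition, and they then remain adjacent or coincide. It follows that the state space stays connected as constraints are added.

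\subsubsection{Local Laplacians}
To bound the spectral gap we square the Laplacian and group the terms. This method goes back to Knabe~\cite{Kna88} and to the Bochner identities of~\cite{BCDP06}. The grouping into triples follows Caputo~\cite{Cap08}. Recent uses with hard constraints include~\cite{GJMPPS26} and~\cite{Haq26}; the latter also gives every legal move rate one.

In our setting, two distinct transpositions generate a copy of $K_{3,3}$ or $K_{2,2}$ in the Cayley graph of $S_N$. An intact $K_{3,3}$ contributes $+1$ to each of its edges, an intact $K_{2,2}$ contributes $0$, and a copy damaged by constraints contributes at least $-1$. Every legal move lies in $N-2$ copies of $K_{3,3}$, and in only $O(D)$ copies with a negative contribution.

\subsection{Techniques for eigenvalues}

\subsubsection{One-sided stability}
Removing short cycles by switchings is the method of~\cite{MWW04}, and Paredes~\cite{Par21} bounded the spectral effect of a cycle removal. For an exact Ramanujan bound, the total effect must be $o(n^{-2/3})$. We therefore estimate the reverse operation.

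Inserting a short cycle changes two edges at a nearly uniform location. Testing with the old extremal eigenvector shows that this lowers $\lambda$ by $O(1/n)$ on average, however localized the eigenvector may be. A random regular graph has about $n^c$ short cycles, so one expects a total loss of about $n^{c-1}$. This is $o(n^{-2/3})$ when $c<1/3$.

\subsubsection{Controlling the bias}
Random insertions do not carry one uniform distribution exactly to the next. We express the error as a covariance with a remainder function, which varies little between typical neighbouring states. We then bound this covariance along the switch dynamics, as in Stein's method for stationary distributions~\cite{BN19}.

Our path coupling does not contract. However, few moves are active at a discrepancy, so it expands very slowly. The spectral gap makes the remainder almost constant long before the discrepancy has time to spread.

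\section{Preliminaries}

\subsection{Notations}
We write $M(x)$ for the partner of $x$ in $M$. A transposition always exchanges two movable points, and $(x\,x)$ denotes the identity. If $y\notin\{x,M(x)\}$, then $(x\,y)M$ is obtained by replacing the pairs at $x$ and $y$ by the two \emph{new pairs} $\{x,M(y)\}$ and $\{y,M(x)\}$. If $y=M(x)$, then $(x\,y)M=M$.

In the \emph{configuration model}, the points are partitioned into cells of sizes $d_1,\dots,d_n$. Contracting the cells turns $M$ into a multigraph $G(M)$. Every simple graph with these degrees arises from exactly $\prod_vd_v!$ matchings. An \emph{$\ell$-cycle} is a partial matching of $\ell$ pairs whose image is a cycle through $\ell$ distinct cells. Loops are $1$-cycles and double edges are $2$-cycles.

\subsection{Markov chain and path coupling}
For nonempty $\Omega\subseteq\cX$, the \emph{switch graph} on $\Omega$ joins $M$ and $sM$ whenever both lie in $\Omega$ and $s$ is a transposition. In that case $s$ is \emph{legal} at $M$. We denote the graph distance by $\dist$. The Laplacian and the transition matrix of the switch dynamics are
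\[
\cL f(M)=\sum_{s\text{ legal at }M}\bigl(f(M)-f(sM)\bigr),\qquad P=I-\frac{\cL}{N(N-1)}.
\]
Both are symmetric and positive semidefinite. For uniform $M\in\Omega$,
\begin{equation}\label{eq:dirichlet}
\Cov(f,\cL h)=\frac12\,\E\sum_{s\text{ legal}}\bigl(f(M)-f(sM)\bigr)\bigl(h(M)-h(sM)\bigr).
\end{equation}
The next two facts are standard; see~\cite[Chapters 12 and 14]{LP17}.

\begin{lemma}\label{lem:standard}
If the second largest eigenvalue of $P$ is at most $1-\gamma$, then $\Var(P^tf)\le e^{-2\gamma t}\Var(f)$ for all $f$. From any initial state, the total variation distance to uniform after $t$ steps is at most $\sqrt{|\Omega|}\,e^{-\gamma t}$.
\end{lemma}

\begin{lemma}[path coupling~\cite{BD97}]\label{lem:path}
Suppose the switch graph is connected. Suppose also that one step from any two adjacent states can be coupled with expected distance at most $\kappa$. Then $t$ steps from any $M,M'$ can be coupled with expected distance at most $\kappa^t\dist(M,M')$.
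\end{lemma}

Lemma~\ref{lem:path} follows from the triangle inequality for the transportation metric, and does not require $\kappa<1$.

\subsection{Eigenvalues of random regular graphs}
Our only input from random matrix theory is edge universality.

\begin{theorem}[\cite{HMY24}]\label{thm:HMY}
Fix $d\ge3$, and let $G$ be a uniform simple $d$-regular graph on $n$ vertices. There is a constant $a_d>0$ such that each of
\[
a_dn^{2/3}\bigl(\lambda_2-2\sqrt{d-1}\bigr)\qquad\text{and}\qquad a_dn^{2/3}\bigl(-\lambda_n-2\sqrt{d-1}\bigr)
\]
converges in distribution to the Tracy--Widom law $\mathrm{TW}_1$.
\end{theorem}

The law $\mathrm{TW}_1$ is continuous and gives mass $0.8319\ldots$ to $(-\infty,0]$.

\section{Active transpositions}

In this section we derive the local consequences of small activity, and then bound the activity of short cycles. We need to handle all the intermediate families that arise when constraints are imposed in order of width.

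\begin{condition}\label{cond:main}
The family $\cC$ has activity at most $D$, where $1\le D\le N/40$. The family $\cA$ satisfies $\cC_{<\ell}\subseteq\cA\subseteq\cC_{\le\ell}$ for a given $\ell\ge1$, called its \emph{level}.
\end{condition}

\subsection{Repairs and discrepancies}
Under Condition~\ref{cond:main}, a transposition is \emph{active} at $M$ if it creates at $M$ a member of $\cC_{\le\ell}$. Otherwise it is \emph{inactive}. At a state of $\Omega(\cA)$, every inactive transposition is legal. For a movable point $x$, let
\[
\cA^x=\cA\cup\{C\in\cC_{\le\ell}: C\text{ covers }x\}.
\]

\begin{lemma}\label{lem:repair}
Assume Condition~\ref{cond:main}. Let $M\in\Omega(\cA)$ and let $x$ be movable.
\begin{enumerate}[(a)]
\item At most $2D$ transpositions that move $x$ are active at $M$.
\item If $z\notin\{x,M(x)\}$ and $(x\,z)$ is inactive at $M$, then $(x\,z)M\in\Omega(\cA^x)$. In particular, $(x\,z)M\in\Omega(\cA^x)$ for all but at most $2D+2$ movable points $z$.
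\item $|\Omega(\cA^x)|\ge|\Omega(\cA)|/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
A constraint created by $(x\,z)$ contains a new pair, so it covers $x$ or $M(x)$. This gives (a).

In (b), the matching $(x\,z)M$ lies in $\Omega(\cA)$ because $(x\,z)$ is inactive. If it violated a member of $\cC_{\le\ell}$ covering $x$, that constraint would contain the new pair at $x$, and so would have been created.

For (c), count the pairs $(M,z)$ with $M\in\Omega(\cA)\setminus\Omega(\cA^x)$ and $M'=(x\,z)M\in\Omega(\cA^x)$. Each $M$ occurs at least $N-2D-2$ times, by (b). Each $M'$ occurs at most $D$ times, since $(x\,z)$ creates at $M'$ a member of $\cC_{\le\ell}$ covering $x$. Finally, $D\le N-2D-2$.
\end{proof}

The next lemma says that two adjacent states disagree about few moves.

\begin{lemma}\label{lem:disagree}
Assume Condition~\ref{cond:main}. Let $s$ be a transposition with $M,sM\in\Omega(\cA)$. There are at most $4D$ transpositions $t$ for which exactly one of $tM$ and $stM$ lies in $\Omega(\cA)$.
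\end{lemma}

\begin{proof}
Write $s=(x\,y)$. A constraint contained in exactly one of $tM$ and $stM$ covers $x$ or $y$.

If $tM\notin\Omega(\cA)$ and $stM\in\Omega(\cA)$, then $t$ creates at $M$ a member of $\cA$ covering $x$ or $y$. This leaves at most $2D$ choices for $t$. In the opposite case, write $stM=(sts)(sM)$. The transposition $sts$ creates such a constraint at $sM$, which again leaves at most $2D$ choices.
\end{proof}

\subsection{The activity of short cycles}

\begin{lemma}\label{lem:cycles}
In either ground space, let the points be partitioned into cells of size at most $d$, where $d\ge3$. The family $\cC$ of all cycles of length at most $g$ has activity at most $8g(d-1)^g$.
\end{lemma}

\begin{proof}
Fix $\ell$, a matching $M\in\Omega(\cC_{<\ell})$ and a point $x$. An \emph{$M$-path with $j$ cells} is a sequence of points $(p_1,q_1,\dots,p_j,q_j)$ such that $p_i\ne q_i$ lie in a common cell, these $j$ cells are distinct, and $\{q_i,p_{i+1}\}\in M$ for $i<j$. Its \emph{ends} are $p_1$ and $q_j$.

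After reversing if necessary, an $M$-path containing $x$ has $x=p_i$ for some $i$. Given $i$, it is determined by at most $d-1$ choices in each cell. Up to reversal, the number of $M$-paths that contain $x$ and have at most $g$ cells is therefore at most
\[
\sum_{j=1}^gj(d-1)^j\le2g(d-1)^g.
\]

Suppose $s=(u\,v)$ creates a cycle $C\in\cC_{\le\ell}$ covering $x$. Cutting $C$ at its new pairs leaves one or two $M$-paths. Let $p,q$ be the ends of the one containing $x$. It suffices to show that $p,q$ determine $s$ up to four choices.

If $C$ has one new pair, that pair is $\{p,q\}$. Hence $s$ is $(p\;M(q))$ or $(q\;M(p))$.

If $C$ has two new pairs, then one of $p,q$ lies in $\{u,M(v)\}$ and the other lies in $\{v,M(u)\}$. We cannot have $\{p,q\}\in M$, since this pair would close the $M$-path to a cycle of $M$ shorter than $C$. Thus $\{p,q\}$ is $\{u,v\}$ or $\{M(u),M(v)\}$, and $s$ is $(p\;q)$ or $(M(p)\;M(q))$.
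\end{proof}

\section{Rapid mixing of the switch dynamics}

This section proves the following theorem.

\begin{theorem}\label{thm:gap}
Under Condition~\ref{cond:main}, the set $\Omega(\cA)$ is nonempty, and the switch dynamics on it has spectral gap at least $1/(2N)$.
\end{theorem}

It follows at once from the next two lemmas, since $N-20D\ge N/2$ and $P=I-\cL/(N(N-1))$.

\begin{lemma}\label{lem:connected}
Under Condition~\ref{cond:main}, the switch graph on $\Omega(\cA)$ is nonempty and connected.
\end{lemma}

\begin{lemma}\label{lem:bochner}
Under Condition~\ref{cond:main}, every nonzero eigenvalue of the Laplacian on $\Omega(\cA)$ is at least $N-20D$.
\end{lemma}

\subsection{Connectivity}

\begin{proof}[Proof of Lemma~\ref{lem:connected}]
The claim holds for the empty family, because transpositions generate $S_N$. Every family in Condition~\ref{cond:main} is reached from the empty family by adding constraints one at a time, in order of width. So assume the claim for a family $\cA$ of level $\ell$, and let $\cB=\cA\cup\{C\}$, where $C\in\cC$ has width $\ell$.

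Fix a movable point $x$ covered by $C$, so that $\Omega(\cA^x)\subseteq\Omega(\cB)$. For $M\in\Omega(\cA)$, define its set of repairs by
\[
U(M)=\{(x\,z)M: z\text{ movable}\}\cap\Omega(\cB).
\]
This set is nonempty by Lemma~\ref{lem:repair}(b). It contains $M$ if $M\in\Omega(\cB)$.

We first show that $U(M)$ lies in one component of $\Omega(\cB)$. If $M\in\Omega(\cB)$, every member of $U(M)$ is equal or adjacent to $M$. Otherwise, take two members $M_i=(x\,z_i)M$ for $i=1,2$; here $z_i\ne x$. Apply Lemma~\ref{lem:repair}(b) to $(\cA,M,x)$ and to each $(\cB,M_i,z_i)$. Since $3(2D+2)+3<N$, there is $z\notin\{x,z_1,z_2\}$ with
\[
(x\,z)M,\quad(z_1\,z)M_1,\quad(z_2\,z)M_2\ \in\ \Omega(\cB).
\]
The product $(z_i\,z)(x\,z_i)(x\,z)$ is an odd permutation of three points, hence a transposition. It maps $(x\,z)M$ to $(z_i\,z)M_i$. Thus both $M_1$ and $M_2$ are connected to $(x\,z)M$ within $\Omega(\cB)$.

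Next, let $M$ and $sM$ be adjacent in $\Omega(\cA)$. By Lemma~\ref{lem:repair}(b), some $t=(x\,z)$ has $tM\in U(M)$ and $tsM\in U(sM)$. These two states differ by the transposition $tst$. So $U(M)$ and $U(sM)$ lie in the same component.

As $\Omega(\cA)$ is connected, all the sets $U(M)$ lie in a single component. Their union is $\Omega(\cB)$.
\end{proof}

\subsection{Local Laplacians}

\begin{proof}[Proof of Lemma~\ref{lem:bochner}]
Fix $M_0\in\cX$ and let $\widetilde\Omega=\{\pi\in S_N:\pi M_0\in\Omega(\cA)\}$. For each transposition $s$, define an operator on functions on $\widetilde\Omega$ by
\[
H_sf(\pi)=\begin{cases}f(\pi)-f(s\pi)&\text{if }s\pi\in\widetilde\Omega,\\0&\text{otherwise,}\end{cases}
\]
and let $H=\sum_sH_s$. If $f$ is an eigenfunction of $\cL$, then $\pi\mapsto f(\pi M_0)$ is an eigenfunction of $H$ with the same eigenvalue. It therefore suffices to prove $H^2\succeq(N-20D)H$.

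A \emph{block} is either the set of three transpositions on three given points, or a set of two disjoint transpositions. Any two distinct transpositions lie in exactly one block. Put $H_B=\sum_{s\in B}H_s$. Since $H_s^2=2H_s$, we have
\begin{equation}\label{eq:square}
H^2=2H+\sum_B\bigl(H_B^2-2H_B\bigr).
\end{equation}

The operator $H_B$ splits over the cosets $\langle B\rangle\pi$. The transpositions in $B$ turn such a coset into $K_{3,3}$ if $|B|=3$, and into $K_{2,2}$ if $|B|=2$. On the coset, $H_B$ is the Laplacian of the subgraph induced by $\widetilde\Omega$.

If that subgraph has an edge, it is $K_{a,b}$ for some $a,b\ge1$. Its nonzero Laplacian eigenvalues are $a+b$, together with $a$ repeated $b-1$ times and $b$ repeated $a-1$ times. Hence, on this coset, $H_B^2-2H_B\succeq\theta H_B$, where
\[
\theta=\begin{cases}
1&\text{if $|B|=3$ and all six elements lie in $\widetilde\Omega$,}\\
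0&\text{if $|B|=2$ and the subgraph is $K_{1,1}$ or $K_{2,2}$,}\\
-1&\text{otherwise.}
\end{cases}
\]
By \eqref{eq:square}, the form $f^{\mathsf T}H^2f$ is at least a weighted sum of $(f(\pi)-f(s\pi))^2$ over the edges $\{\pi,s\pi\}$ in $\widetilde\Omega$. The weight of an edge is $2$ plus the sum of $\theta$ over the cosets $\langle B\rangle\pi$ with $s\in B$.

Fix such an edge, with $s=(x\,y)$ and $M=\pi M_0$. There are $N-2$ blocks of size three containing $s$, one for each third point $z$. The other four elements of the coset correspond to
\[
(x\,z)M,\qquad(y\,z)M,\qquad(x\,z)sM,\qquad(y\,z)sM.
\]
By Lemma~\ref{lem:repair}(a), all four lie in $\Omega(\cA)$ for all but at most $8D$ values of $z$.

A block $\{s,t\}$ has $\theta=-1$ only if exactly one of $tM$ and $stM$ lies in $\Omega(\cA)$. By Lemma~\ref{lem:disagree}, this happens for at most $4D$ choices of $t$. The weight of the edge is thus at least
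\[
2+(N-2)-2\cdot8D-4D=N-20D.\qedhere
\]
\end{proof}

\subsection{Slow growth of discrepancies}
The following coupling is needed in Section~\ref{sec:eigen}.

\begin{lemma}\label{lem:slow}
Assume Condition~\ref{cond:main}, and let $M,sM\in\Omega(\cA)$ for a transposition $s$. For every $k\ge0$, the states $X_k,Y_k$ reached in $k$ steps from $M$ and $sM$ can be coupled so that
\[
\E\dist(X_k,Y_k)\le\exp\left(\frac{4Dk}{N(N-1)}\right).
\]
\end{lemma}

\begin{proof}
Consider one step from $M$ and $sM$. Let the two copies stay put together. When the first proposes $t$, let the second propose $sts$, which is also uniform. The proposed states are $tM$ and $stM$.

If both proposals are accepted or both are rejected, the distance is at most $1$. Otherwise it is at most $2$, and by Lemma~\ref{lem:disagree} this happens with probability at most $4D/(N(N-1))$. Now apply Lemma~\ref{lem:path}.
\end{proof}

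\section{Analysis of the main algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
All widths are at most $N$, so $\cC$ itself has level $N$. The mixing bound follows from Theorem~\ref{thm:gap}, Lemma~\ref{lem:standard} and $|\cX|\le N^N$.

Now let $\cC$ be testable, and list the movable points as $x_1,\dots,x_N$. For $1\le\ell\le N$ and $0\le j\le N$, put
\[
\cA_{\ell,j}=\cC_{<\ell}\cup\{C\in\cC_{\le\ell}:C\text{ covers one of }x_1,\dots,x_j\}.
\]
These families satisfy Condition~\ref{cond:main}, and membership in $\Omega(\cA_{\ell,j})$ can be tested in polynomial time. They form a chain from $\cA_{1,0}=\emptyset$ to $\cA_{N,N}=\cC$, in which $\cA_{\ell,j}=(\cA_{\ell,j-1})^{x_j}$ and $\cA_{\ell+1,0}=\cA_{\ell,N}$.

To find an initial state, start from any $M\in\cX$ and follow this chain. If $M\in\Omega(\cA_{\ell,j-1})$, then Lemma~\ref{lem:repair}(b) gives a point $z$ with $(x_j\,z)M\in\Omega(\cA_{\ell,j})$. We find it by trying all points.

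For counting, we use the standard product estimator~\cite{JVV86}. We have
\[
|\Omega(\cC)|=|\cX|\prod_{\ell=1}^N\prod_{j=1}^N\frac{|\Omega(\cA_{\ell,j})|}{|\Omega(\cA_{\ell,j-1})|}.
\]
Each ratio lies in $[1/2,1]$ by Lemma~\ref{lem:repair}(c). It is the probability of a testable event under the uniform distribution on $\Omega(\cA_{\ell,j-1})$, which we can sample by Theorem~\ref{thm:gap}. With $\mathrm{poly}(N,1/\varepsilon)$ samples, each ratio is estimated to relative error $\varepsilon/(2N^2)$ with failure probability at most $1/(4N^2)$. The product then has relative error at most $\varepsilon$ with probability at least $3/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
Let $\cC$ be the family of cycles of length at most $g$ in the configuration model. By Lemma~\ref{lem:cycles} and \eqref{eq:regime}, its activity is at most $N/40$. It is testable, since breadth-first search finds the shortest cycle through an edge. As $g\ge2$, every $M\in\Omega(\cC)$ gives a simple graph, and each required graph arises $\prod_vd_v!$ times. The result follows from Theorem~\ref{thm:general}.
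\end{proof}

\section{Analysis of the eigenvalues}\label{sec:eigen}

Throughout this section and Appendix~\ref{app}, fix $d\ge3$ and $c\in(0,1)$. Implied constants depend only on $d$ and $c$. Let $n$ be large, and let $2\le g\le c\log_{d-1}n$. We work in the $d$-regular configuration model, where $N=dn$ and $\cC$ is the family of cycles of length at most $g$. Its activity is at most
\[
D=8g(d-1)^g=O(n^c\log n),
\]
so $D\le N/40$. We write $\E_\cA$ for expectation under the uniform distribution on $\Omega(\cA)$.

\begin{definition}[stable function]
Let $L\ge1$. A function $F:\cX\to[0,1]$ is \emph{$L$-stable} if for every $M\in\cX$ there are weights $w_M(x)\ge0$ with $\sum_xw_M(x)\le L$ such that
\[
F(M)-F\bigl((x\,y)M\bigr)\le w_M(x)+w_M(y)\qquad\text{for all }x\ne y.
\]
\end{definition}

The main theorem of this section compares graphs of large girth with all simple regular graphs.

\begin{theorem}\label{thm:compare}
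Every $L$-stable function $F$ satisfies
\[
\E_{\cC}F\le\E_{\cC_{\le2}}F+O\bigl(Ln^{c-1}\log^6n\bigr).
\]
\end{theorem}

\subsection{Imposing one constraint}
Fix a family $\cA$ of level $\ell$, where $3\le\ell\le g$. Let $\cD=\cC_{\le\ell}\setminus\cA$ be the family of $\ell$-cycles that are not yet forbidden, and let $u(M)$ be the number of its members contained in $M$. In this subsection, probabilities, legality, $\cL$ and $P$ refer to $\Omega(\cA)$.

\begin{lemma}\label{lem:cov}
Every $L$-stable function $F$ satisfies $-\Cov(F,u)\le O\bigl(LgD\log N/N\bigr)$, uniformly in $\cA$.
\end{lemma}

We begin by decomposing $u$. Let $\cre(M,s)$ be the number of members of $\cD$ that $s$ creates at $M$, and let $\des(M,s)=\cre(sM,s)$ be the number that it destroys.

A transposition destroys an $\ell$-cycle of $M$ exactly when it moves one of the $2\ell$ covered points and is not itself one of the $\ell$ pairs. The number of these transpositions is
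\[
\nu=\binom N2-\binom{N-2\ell}2-\ell\ \ge\ 2\ell(N-2\ell)\ \ge\ N.
\]
Thus $\sum_s\des(M,s)=\nu u(M)$. Since $u(M)-u(sM)=\des(M,s)-\cre(M,s)$, we obtain
\begin{equation}\label{eq:decomp}
\nu u=\cL u+R,\qquad R(M)=\sum_{s\text{ legal}}\cre(M,s)+\sum_{s\text{ not legal}}\des(M,s).
\end{equation}
Any matching contains at most $N(d-1)^\ell\le N^2$ cycles of length $\ell$. Hence $\cre$ and $\des$ are at most $N^2$, and $0\le R\le N^4$.

Set $r=\lceil13/(1-c)\rceil$ and $K=4^{r+1}$. Call $M\in\Omega(\cA)$ \emph{light} if each point is covered by at most $K$ of the $\ell$-cycles of $M$, and each transposition creates at most $K$ cycles of length $\ell$ at $M$. The following two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:light}
A uniform $M\in\Omega(\cA)$ is light with probability at least $1-N^{-10}$.
\end{lemma}

\begin{lemma}\label{lem:lipschitz}
If $X,Y\in\Omega(\cA)$ are light, then $|R(X)-R(Y)|\le\Lambda\dist(X,Y)$, where $\Lambda=176K^2\ell D$.
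\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cov}]
We bound the two terms of \eqref{eq:decomp} separately.

\smallskip\noindent\underline{The term $\cL u$.}
The map $(M,s)\mapsto(sM,s)$ is an involution on the legal moves, and it exchanges $\cre$ and $\des$. So \eqref{eq:dirichlet} gives
\[
-\Cov(F,\cL u)=\E\sum_{s\text{ legal}}\bigl(F(M)-F(sM)\bigr)\cre(M,s).
\]
If $M$ is light, then by stability and Lemma~\ref{lem:repair}(a) the inner sum is at most
\[
\sum_xw_M(x)\sum_{y\ne x}\cre\bigl(M,(x\,y)\bigr)\le2KDL.
\]
For every $M$ it is at most $N^4$. By Lemma~\ref{lem:light},
\begin{equation}\label{eq:first}
-\Cov(F,\cL u)\le2KDL+N^{-6}.
\end{equation}

\smallskip\noindent\underline{The term $R$.}
Let $T=\lceil20N\ln N\rceil$. Telescoping $R-P^TR$ gives
\begin{equation}\label{eq:telescope}
\Cov(F,R)=\Cov(F,P^TR)+\frac1{N(N-1)}\sum_{k=0}^{T-1}\Cov(F,\cL P^kR).
\end{equation}
By Theorem~\ref{thm:gap} and Lemma~\ref{lem:standard}, we have $|\Cov(F,P^TR)|\le e^{-T/(2N)}N^4\le N^{-6}$.

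Fix $k<T$. Let $b_k(M)$ be the probability that the chain started at $M$ is at a state that is not light after $k$ steps. By stationarity, $\E b_k\le N^{-10}$. Since $DT/N^2=o(1)$, the coupling of Lemma~\ref{lem:slow} has expected distance at most $2$. With Lemma~\ref{lem:lipschitz}, this gives, for every legal move,
\[
\bigl|P^kR(M)-P^kR(sM)\bigr|\le2\Lambda+N^4\bigl(b_k(M)+b_k(sM)\bigr).
\]
The involution on legal moves and the stability of $F$ give
\[
\frac12\,\E\sum_{s\text{ legal}}|F(M)-F(sM)|=\E\sum_{s\text{ legal}}\bigl(F(M)-F(sM)\bigr)_+\le LN.
\]
The involution also gives
\[
\frac12\,\E\sum_{s\text{ legal}}\bigl(b_k(M)+b_k(sM)\bigr)\le N^2\,\E b_k\le N^{-8}.
\]
Substituting these bounds into \eqref{eq:dirichlet} and using $0\le F\le1$, we get
\[
|\Cov(F,\cL P^kR)|\le2\Lambda LN+N^{-4}.
\]
Hence \eqref{eq:telescope} yields $|\Cov(F,R)|=O(\Lambda L\log N)=O(LgD\log N)$.

Combining this with \eqref{eq:decomp}, \eqref{eq:first} and $\nu\ge N$ proves the lemma.
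\end{proof}

\subsection{Imposing all constraints}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Let $\beta=O(LgD\log N/N)$ be the positive bound in Lemma~\ref{lem:cov}. Fix $3\le\ell\le g$. We pass from $\cC_{<\ell}$ to $\cC_{\le\ell}$ one constraint at a time, choosing the order as we go.

Let $\cA$ be the current family, and suppose $\cD=\cC_{\le\ell}\setminus\cA$ is nonempty. Write $\one_C$ for the indicator of $C\subseteq M$, so that $u=\sum_{C\in\cD}\one_C$. By Lemma~\ref{lem:cov}, some $C\in\cD$ has $-\Cov(F,\one_C)\le\beta/|\cD|$. Lemma~\ref{lem:repair}(c), applied to a point covered by $C$, gives $\E_\cA\one_C\le1/2$. Therefore
\[
\E_{\cA\cup\{C\}}F-\E_\cA F=\frac{-\Cov(F,\one_C)}{1-\E_\cA\one_C}\le\frac{2\beta}{|\cD|}.
\]
We add this $C$ to $\cA$ and repeat. There are at most $N^{2\ell}$ cycles of length $\ell$, so summing the harmonic series gives
\[
\E_{\cC_{\le\ell}}F-\E_{\cC_{<\ell}}F\le2\beta(1+2\ell\ln N).
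\]
The sum over $\ell$ is $O(\beta g^2\log N)=O(Lg^3D\log^2N/N)=O(Ln^{c-1}\log^6n)$.
\end{proof}

\subsection{The Ramanujan property}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
For $f\in\mathbb R^n$ and a point $x$, write $f_x$ for the value of $f$ on the cell of $x$. For $M\in\cX$, define
\[
Q_M(f)=2\sum_{\{x,y\}\in M}f_xf_y,\qquad\lambda(M)=\max\bigl\{|Q_M(f)|:\|f\|_2=1,\ f\perp\one\bigr\}.
\]
Since $Q_M$ is the quadratic form of the adjacency matrix, $\lambda(M)=\lambda(G(M))$ whenever $G(M)$ is simple.

Let $f$ attain the maximum for $M$, and put $w(x)=2\bigl(f_x^2+f_{M(x)}^2\bigr)$. These weights sum to $4d$. For $s=(x\,y)$ with $y\ne M(x)$,
\[
\lambda(M)-\lambda(sM)\le|Q_M(f)-Q_{sM}(f)|=2\,|f_x-f_y|\,|f_{M(x)}-f_{M(y)}|\le w(x)+w(y).
\]
If $y=M(x)$, the left side is zero.

For $\theta\in\mathbb R$ and $\eta\in(0,1]$, let $\varphi$ equal $0$ up to $\theta$, equal $1$ from $\theta+\eta$ on, and be linear in between. It is nondecreasing and $1/\eta$-Lipschitz, so $\varphi(\lambda(M))$ is $(4d/\eta)$-stable. Let $G_0$ be a uniform simple $d$-regular graph on $[n]$. Theorem~\ref{thm:compare} gives
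\begin{equation}\label{eq:tail}
\Pr[\lambda(G)\ge\theta+\eta]\le\Pr[\lambda(G_0)>\theta]+O\bigl(\eta^{-1}n^{c-1}\log^6n\bigr).
\end{equation}

For (i), take $\eta=\frac12n^{-\min\{2/3,1-c\}}\log^7n$ and $\theta=2\sqrt{d-1}+\eta$. The error term in \eqref{eq:tail} is $o(1)$. As $\eta n^{2/3}\to\infty$, Theorem~\ref{thm:HMY} gives $\Pr[\lambda(G_0)>\theta]=o(1)$.

For (ii), take $\eta=n^{c-1}\log^7n$ and $\theta=2\sqrt{d-1}-\eta$. The error term is again $o(1)$. Since $c<1/3$, we have $\eta n^{2/3}\to0$. By Theorem~\ref{thm:HMY} and a union bound over the two ends of the spectrum,
\[
\Pr\bigl[\lambda(G)\ge2\sqrt{d-1}\bigr]\le2(1-0.8319)+o(1),
\]
which is less than $0.34$ for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ramanujan}]
Take $g=\lfloor c\log_{d-1}n\rfloor$, and sample $G$ by Theorem~\ref{thm:girth} with $\varepsilon=0.01$. By Theorem~\ref{thm:spectrum}(ii), it is Ramanujan with probability at least $0.65$.

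Let $A$ be its adjacency matrix and $J$ the all-ones matrix. Then $G$ is Ramanujan exactly when the rational matrix $4(d-1)I-(A-dJ/n)^2$ is positive semidefinite. This can be decided in polynomial time, and we repeat until the test succeeds.
\end{proof}

\section{Applications}\label{sec:applications}

Both applications use the bipartite ground space.

\subsection{Tanner graphs}

\begin{theorem}
Let $d\ge3$ and $g\ge2$. Prescribe degrees in $[d]$ on the two sides of a bipartition, with sum $N$ on each side. If \eqref{eq:regime} holds, then the bipartite graphs with these degrees and girth greater than $g$ have a polynomial-time almost uniform sampler. Their number has an FPRAS.
\end{theorem}

\begin{proof}
Give each vertex a cell whose size is its degree, and let the points on one side be movable. Lemma~\ref{lem:cycles} holds in this space, so the proof of Theorem~\ref{thm:girth} applies unchanged.
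\end{proof}

\subsection{Graph packings}
Let $G_1,G_2$ be graphs on $n$ vertices with maximum degrees $\Delta_1,\Delta_2\ge1$. A \emph{packing} is a bijection $V(G_1)\to V(G_2)$ that maps no edge to an edge. Sauer and Spencer~\cite{SS78} proved that one exists if $2\Delta_1\Delta_2<n$.

\begin{theorem}
If $120\Delta_1\Delta_2\le n$, then the packings of $G_1$ and $G_2$ have a polynomial-time almost uniform sampler. Their number has an FPRAS.
\end{theorem}

\begin{proof}
Let the points of $V(G_1)$ be movable, so that $N=n$. The constraints are the sets $\{(x,a),(v,b)\}$ with $xv\in E(G_1)$ and $ab\in E(G_2)$. This family is testable.

Fix a bijection $M$ and $x\in V(G_1)$, and suppose $s$ creates $\{(x,a),(v,b)\}$. In the bipartite space, a new pair determines $s$. There are three cases.
\begin{itemize}
\item If $(x,a)\in M$, there are at most $\Delta_1\Delta_2$ choices for the new pair $(v,b)$.
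\item If $(v,b)\in M$, there are at most $\Delta_1\Delta_2$ choices for the new pair $(x,a)$.
\item If both pairs are new, then $s=(x\,v)$, which leaves at most $\Delta_1$ choices.
\end{itemize}
Points of $V(G_2)$ are treated symmetrically. The activity is thus at most $3\Delta_1\Delta_2\le N/40$, and Theorem~\ref{thm:general} applies.
\end{proof}

\appendix

\section{Missing proofs in Section~\ref{sec:eigen}}\label{app}

\subsection*{Proof of Lemma~\ref{lem:light}}
We first claim that every partial matching $S$ with $h\le rg$ pairs satisfies
\begin{equation}\label{eq:spread}
\Pr[S\subseteq M]\le(N-2D-2h)^{-h}\le2N^{-h}.
\end{equation}
Fix a pair $\{x,y\}\in S$, and let $M\in\Omega(\cA)$ contain $S$. By Lemma~\ref{lem:repair}(a), at least $N-2D-2h$ points $z$ are not covered by $S$ and have $(x\,z)$ inactive at $M$. For each of them, $(x\,z)M$ lies in $\Omega(\cA)$ and contains the other pairs of $S$. This matching determines $z$, as the partner of $y$, and hence determines $M$.

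Induction on $h$ now gives the first inequality in \eqref{eq:spread}. The second holds because $h(D+h)/N=o(1)$.

Since $\ell\ge3$, the graph $G(M)$ is simple. Fix distinct vertices $a,b$, and let $\Gamma$ be the union of $\{a,b\}$ and all $a$--$b$ paths with at most $g$ edges. We build $\Gamma$ from the edgeless graph on $\{a,b\}$ by adding \emph{ears}. An ear is a path of at most $g$ edges not used before, whose two ends are old vertices and whose interior vertices are new.

As long as some edge of $\Gamma$ is missing, an ear is available. Indeed, take an $a$--$b$ path with at most $g$ edges through that edge, and follow it in both directions to the first old vertex.

If the construction ends with fewer than $r$ ears, the cycle space of $\Gamma$ has dimension less than $r$. Any two $a$--$b$ paths differ by an element of this space, so $\Gamma$ has at most $2^r$ such paths.

Otherwise, $M$ contains the pairs of a sequence of $r$ ears. Given the earlier ears, an ear with $j$ edges has at most $((rg+2)d)^2$ choices for its two end points. Each of its $j-1$ interior vertices has at most $N(d-1)$ choices for the two points used there. By \eqref{eq:spread}, this case has probability at most
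\[
2\left(\bigl((rg+2)d\bigr)^2\sum_{j=1}^g\frac{(d-1)^{j-1}}N\right)^r=O\bigl(n^{-(1-c)r}\log^{2r}n\bigr)=O\bigl(n^{-13}\log^{2r}n\bigr).
\]
Take a union bound over $a,b$. With probability at least $1-N^{-10}$, any two vertices are joined by at most $2^r$ paths with at most $g$ edges. We count the trivial path as the only path from a vertex to itself.

Such a matching $M$ is light. An $\ell$-cycle of $M$ covering a given point consists of the edge at that point and one such path, so there are at most $2^r$ of them. A cycle created by a transposition consists either of one new pair and one path, or of both new pairs and two paths. In the latter case the ends can be joined in two ways. Hence at most $2\cdot2^r+2\cdot4^r\le K$ cycles of length $\ell$ are created. \qed

\subsection*{Proof of Lemma~\ref{lem:lipschitz}}
Let $Z=\{x:X(x)\ne Y(x)\}$. One move changes the partners of at most four points, so $|Z|\le4\dist(X,Y)$.

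Let $Z^+$ consist of $Z$ together with all points on those $\ell$-cycles of $X$ or $Y$ that cover a point of $Z$. Since $X$ and $Y$ are light,
\[
|Z^+|\le(1+4\ell K)|Z|\le5\ell K|Z|.
\]
Call a transposition \emph{exceptional} if one of the following holds:
\begin{itemize}
\item it creates, at $X$ or at $Y$, a member of $\cC_{\le\ell}$ covering a point of $Z$;
\item it moves a point of $Z^+$, and it is active at $X$ or at $Y$.
\end{itemize}
By the activity bound and Lemma~\ref{lem:repair}(a), the number of exceptional transpositions is at most
\[
2D|Z|+4D|Z^+|\le22\ell KD|Z|.
\]
At a light state, each transposition contributes between $0$ and $2K$ to $R$. It remains to show that a transposition $s=(x\,y)$ that is not exceptional contributes equally to $R(X)$ and $R(Y)$.

If $s$ is inactive at both states, then it is legal at both and contributes zero to both.

Otherwise $x,y\notin Z^+$. Then $sX$ and $sY$ agree at every point outside $Z$, as do $X$ and $Y$. So a constraint that covers no point of $Z$ is created, or destroyed, by $s$ at $X$ exactly when the same happens at $Y$.

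Every member of $\cC_{\le\ell}$ that $s$ creates at either state avoids $Z$, because $s$ is not exceptional. Thus $s$ is legal at both states or at neither, and $\cre(X,s)=\cre(Y,s)$. Every $\ell$-cycle that $s$ destroys at either state covers $x$ or $y$, so it avoids $Z$ by the definition of $Z^+$. Thus $\des(X,s)=\des(Y,s)$.

We conclude that
\[
|R(X)-R(Y)|\le2K\cdot22\ell KD|Z|\le176K^2\ell D\dist(X,Y).
\]
This proves the lemma. \qed

\end{document}
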